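\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{palatino}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Grk}{Grk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\begin{document}

\title[Goldie Ranks of Primitive Ideals]{Goldie Ranks of Primitive Ideals and Quantization of Nilpotent Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
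We compute the Goldie rank of every primitive ideal in the enveloping algebra of a complex semisimple Lie algebra. This decides which primitive quotients are domains, as a quantization of a nilpotent orbit must be. We first read off the Goldie rank from the multiplicities of Harish-Chandra bimodules. The result is a finite formula, in terms of Kazhdan-Lusztig polynomials, for the unknown scalars in Joseph's Goldie rank polynomials. We then use reduction modulo $p$ to prove that the upper bound of Losev and Panin, which comes from finite $W$-algebras, is an equality in all types.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a simply connected complex semisimple group with Lie algebra $\mf{g}$, and let $U = U(\mf{g})$. The orbit method seeks to quantize the ring $R(\mc{O})$ of regular functions on a nilpotent orbit $\mc{O} \subset \mf{g}$. For a large family of symplectic orbits, Barbasch \cite{B} found a primitive quotient $U/I$ isomorphic to $R(\mc{O})$ as a $G$-module. Wong \cite{W} used the expansion of this module in terms of the $\Ind_T^G(\xi)$ to compute multiplicities and to detect the non-normality of $\overline{\mc{O}}$. Quantizations have since been studied for all classical orbit closures \cite{BW} and for all orbit covers \cite{LMM}.\\

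These algebras are domains, so they give \textbf{completely prime} primitive ideals of $U$. The converse problem, to decide which primitive ideals are completely prime, underlies Vogan's form of the orbit method (\cite{V}, \cite{MG}). It was solved for $\mf{gl}_n$ by M{\oe}glin \cite{Mo}. It is a special case of an old problem on enveloping algebras. If $I$ is primitive, the ring of fractions of $U/I$ is the ring of $r \times r$ matrices over a division ring, and one asks for the \textbf{Goldie rank} $r = \Grk(U/I)$. The ideal is completely prime exactly when $r = 1$.\\

We fix some notation, with \cite{Ja} as a general reference. Let $T \subset G$ be a maximal torus, with weight lattice $X$, positive roots $\Delta^+$ and Weyl group $W$, and let $(\ ,\ )$ be the Killing form. Write $M(\eta)$ and $L(\eta)$ for the Verma module and the simple module of highest weight $\eta - \rho$, and $I(\eta)$ for the annihilator of $L(\eta)$. Call $\lambda \in \mf{t}^*$ \textbf{dominant} if $\langle \lambda, \alpha^\vee \rangle \notin \bb{Z}_{<0}$ for all $\alpha \in \Delta^+$.

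Suppose $\lambda$ is regular and dominant, with integral Weyl group $W_\lambda$. For $x \in W_\lambda$ write
$$\ch L(x\lambda) = \sum_{y \in W_\lambda} a_{x,y} \ch M(y\lambda).$$
Up to sign, the $a_{x,y}$ are values at $1$ of Kazhdan-Lusztig polynomials. Each primitive ideal with infinitesimal character $\lambda$ is $I(d\lambda)$ for a unique Duflo involution $d \in W_\lambda$. Its associated variety is an orbit closure $\overline{\mc{O}}$ \cite{J2}, and we put
$$m = |\Delta^+| - \tfrac{1}{2}\dim \mc{O}.$$

\begin{theorem}[Joseph - \cite{J1}] \label{thm:joseph}
There is a scalar $c$ such that
$$\Grk(U/I(d\mu)) = c \sum_{y \in W_\lambda} a_{d,y} \langle y\mu, \rho^\vee \rangle^m$$
for every dominant $\mu \in \lambda + X$ such that the translation of $L(d\lambda)$ to $\mu$ is nonzero.
\end{theorem}

Every primitive ideal lies in such a family, so what remains is to find $c$. This was done in type $A$ (\cite{P2}, \cite{Bru}), and by Losev \cite{Lo3} for integral $\lambda$, apart from a few possible exceptions in the exceptional types. To our knowledge the general case has been open. It includes the ideals attached to all non-special orbits. Our first theorem determines $c$ in all cases.\\

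\noindent \textbf{Theorem A.}\ \textit{
Let $\lambda$ be regular and dominant, $d \in W_\lambda$ a Duflo involution, and $I = I(d\lambda)$. Let $\mc{C}$ be the Kazhdan-Lusztig cell $\{x \in W_\lambda \mid I(x^{-1}\lambda) = I\}$, and put
$$q_x(\mu) = \sum_{y \in W_\lambda} a_{x,y}\,(y\mu,\lambda)^m.$$
Then the numbers $q_x(\mu)$, for $x \in \mc{C}$ and $\mu \in \lambda + X$, generate an infinite cyclic group $\Gamma$, and
$$\Grk(U/I) = [\Gamma : \bb{Z}\, q_d(\lambda)].$$}

This is a finite computation. Since $q_x$ is a polynomial of degree $m$, it suffices to take $\mu = \lambda + \sum n_i \varpi_i$ with $n_i \geq 0$ and $\sum n_i \leq m$, where the $\varpi_i$ are the fundamental weights. For example, take $G = Sp(6,\bb{C})$, $\lambda = (\frac{3}{2},1,\frac{1}{2})$ and $d = 1$. Then $\mc{C} = \{1\}$, and $q_1(\mu)$ is proportional to $(\mu_1^2 - \mu_3^2)\mu_2$. This polynomial takes even values on $\lambda + X$ and the value $2$ at $\lambda$, so $I(\lambda)$ is completely prime. See also Examples \ref{eg:maximal} and \ref{eg:sp6}.\\

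Our second theorem expresses the Goldie rank through the geometry of $\mc{O}$. Let $(e,h,f)$ be an $\mf{sl}_2$-triple with $e \in \mc{O}$, and let $Q$ be its centralizer in $G$. The group $Q$ acts on the finite $W$-algebra $\mc{W}$ of $e$. A primitive ideal $I$ with associated variety $\overline{\mc{O}}$ determines a $Q$-orbit of finite dimensional simple $\mc{W}$-modules (see Section \ref{sec:W}). Let $V$ be one of them, with stabilizer $Q_V \subset Q$. Then $V$ is a projective representation of $Q_V$. Let $d_V$ be the greatest common divisor of the dimensions of all projective representations of $Q_V$ with the same multiplier as $V$.

Premet \cite{P2} proved that $\Grk(U/I)$ divides $\dim V$, and showed that the two can differ. The best known bound is the following.

\begin{theorem}[Losev-Panin - \cite{LP}] \label{thm:LP}
The number $d_V$ is the index of the equivariant Azumaya algebra with fiber $\End(V)$ on the cover of $\mc{O}$ defined by $Q_V$. Moreover, $\Grk(U/I) \leq \dim V/d_V$.
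\end{theorem}

Losev and Panin conjectured that equality holds, at least for classical $\mf{g}$. We prove that it always does.\\

\noindent \textbf{Theorem B.}\ \textit{
For every complex semisimple Lie algebra $\mf{g}$ and every primitive ideal $I \subset U(\mf{g})$,
$$\Grk(U/I) = \dim V/d_V.$$}

Thus $U/I$ is a domain if and only if the Azumaya algebra that it quantizes is generically a division algebra.\\

Both theorems rest on Proposition \ref{prop:gcd}, which says that Harish-Chandra bimodules suffice to detect the Goldie rank. Its proof adapts to the ring $U/I$ the idea of Merkurjev's comparison of equivariant and ordinary $K$-theory \cite{Me}, which is applied to Azumaya algebras in \cite{LP}. For Theorem B we construct equivariant modules of small multiplicity in characteristic $p$, and show that their multiplicities are already attained by virtual modules in characteristic zero. Reduction modulo $p$ was brought to bear on Goldie ranks by Premet \cite{P2}. Harish-Chandra bimodules in the two characteristics are compared, by other methods, by Bezrukavnikov and Losev \cite{BL}.

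\section{Multiplicities of Harish-Chandra Bimodules}
Throughout, $I$ is a primitive ideal with associated variety $\overline{\mc{O}}$, and $A = U/I$. We identify $\mf{g}$ with $\mf{g}^*$ and write $\mc{N}$ for the nilpotent cone. The definitions below make sense over $\bb{C}$ and over an algebraically closed field of large characteristic.\\

An \textbf{equivariant module} is a finitely generated left $U$-module $M$ with a rational action of $G$ such that $g(uv) = (gu)(gv)$ for $g \in G$, $u \in U$, $v \in M$. We do not require the differential of the $G$-action to be the given action of $\mf{g}$. Over $\bb{C}$, the difference of the two defines a right action of $U$, and equivariant modules are the same as Harish-Chandra bimodules. If $E$ is a finite dimensional $G$-module, $M \otimes E$ denotes the equivariant module on which $G$ acts diagonally and $U$ acts on the first factor only. We identify the representation ring $\mathrm{Rep}(G)$ with $\bb{Z}[X]^W$.

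We only consider equivariant modules for which $\gr M$, taken for a $G$-stable good filtration, is supported on $\mc{N}$. If it is supported on $\overline{\mc{O}}$, its length at the generic point of $\overline{\mc{O}}$ is the \textbf{multiplicity} $\mult(M)$.\\

Let $\mf{r} \subset \mf{g}$ be the span of the root vectors. Since $\mc{N} \cap \mf{t} = 0$, the module $\gr M$ is finitely generated over $S(\mf{r})$. Put
$$\Psi(M) = \sum_i (-1)^i \ch \mathrm{Tor}_i^{S(\mf{r})}\big(\gr M,\ S(\mf{r})/(\mf{r})\big) \in \bb{Z}[X]^W.$$
We expand elements of $\bb{Z}[X]$ as power series on $\mf{t}$.

\begin{lemma} \label{lem:psi} \mbox{}
\begin{enumerate}
\item[(a)] $\Psi$ does not depend on the filtration, is additive, and satisfies $\Psi(M \otimes E) = \Psi(M)\ch E$.
\item[(b)] There is a homogeneous polynomial $\psi_{\mc{O}}$ of degree $2m$ such that
$$\Psi(M) = \mult(M)\,\psi_{\mc{O}} + (\text{terms of higher degree})$$
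whenever $\gr M$ is supported on $\overline{\mc{O}}$.
\item[(c)] Over $\bb{C}$, $M$ is a finite sum $\sum c_\xi \Ind_T^G(\xi)$ as a virtual $G$-module, and $\Psi(M) = \sum_\xi c_\xi \sum_{w \in W} e^{w\xi}$. In particular, $\Psi$ determines the $G$-structure of a virtual equivariant module.
\end{enumerate}
\end{lemma}
\begin{proof}
The class of $\gr M$ in the Grothendieck group $K^G(\mc{N})$ is independent of the filtration and additive in $M$. This gives (a).

For (b), note that $\Psi(M)$ comes from the $T \times \bb{G}_m$-equivariant $K$-polynomial of $\gr M$ over $S(\mf{r})$ by forgetting the grading. The support of this module has codimension at least $2|\Delta^+| - \dim \mc{O} = 2m$. Hence the $K$-polynomial has no terms of degree less than $2m$. Its term of degree $2m$ is the multidegree \cite[Section 8.5]{MS}, which equals $\mult(M)$ times that of $R(\overline{\mc{O}})$.

For (c), let $\mc{B}$ be the flag variety. The group $K^G(\mc{N})$ is spanned by the derived direct images of the line bundles $\mc{L}_\xi$ on $T^*\mc{B}$ \cite{Be}. The $G$-character of such a direct image is $\Ind_T^G(\xi)$, and these characters are linearly independent for dominant $\xi$. By the fixed point formula on $\mc{B}$, its $K$-polynomial is
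$$\prod_{\alpha > 0}(1 - te^{\alpha})(1 - te^{-\alpha}) \cdot \sum_{w \in W} \frac{e^{w\xi}}{\prod_{\alpha > 0}(1 - e^{-w\alpha})(1 - te^{w\alpha})},$$
where $t$ records the grading. At $t = 1$ this is $\sum_w e^{w\xi}$.
\end{proof}

Let $\delta$ be regular and dominant. For $L$ in the BGG category, with weights in $\delta + X$, let $\mc{H}(\delta,L)$ be the $G$-finite part of $\Hom_{\bb{C}}(M(\delta),L)$. By Bernstein and Gelfand \cite{BG}, $\mc{H}(\delta,-)$ is an equivalence onto the category of Harish-Chandra bimodules with right infinitesimal character $\delta$. If $\ch L = \sum a_\eta \ch M(\eta)$, then
\begin{equation} \label{eq:BG}
\mc{H}(\delta,L) \cong \sum_\eta a_\eta \Ind_T^G(\eta - \delta)
\end{equation}
as virtual $G$-modules. The next lemma is in the spirit of \cite{J1}. We include a proof of the form that we need.

\begin{lemma} \label{lem:kappa}
We have $\psi_{\mc{O}} \neq 0$. There is a constant $\kappa \neq 0$, depending only on $\mc{O}$, such that
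$$\sum_\eta a_\eta\, (\eta,\delta)^m = \kappa \cdot \mult(\mc{H}(\delta,L))$$
whenever $L$ is simple and $\gr \mc{H}(\delta,L)$ is supported on $\overline{\mc{O}}$.
\end{lemma}
\begin{proof}
Let $\Box$ be the Laplacian on $\mf{t}$. Apply $\Box^k$ to $\Psi(\mc{H}(\delta,L))$ and evaluate at $0$. By Lemma \ref{lem:psi} and \eqref{eq:BG}, the number
$$|W| \sum_\eta a_\eta\, (\eta - \delta, \eta - \delta)^k$$
is zero for $k < m$, and equals $\mult(\mc{H}(\delta,L))\,\Box^m\psi_{\mc{O}}$ for $k = m$. All $\eta$ that occur are $W$-conjugate, so $(\eta-\delta,\eta-\delta) = C - 2(\eta,\delta)$ with $C$ independent of $\eta$. By induction, $\sum a_\eta (\eta,\delta)^k = 0$ for $k < m$. The formula follows, with $\kappa = \Box^m \psi_{\mc{O}}/((-2)^m|W|)$.

It remains to show that $\kappa \neq 0$. By Duflo's theorem, $I$ is the annihilator of a simple highest weight module $L = L(\eta_0)$, whose Gelfand-Kirillov dimension is $\frac{1}{2}\dim \mc{O}$ \cite{Ja}. Up to a unit, $\sum a_\eta e^\eta$ is the $K$-polynomial of $\gr L$ over the symmetric algebra on the negative root vectors. This grading is positive and the support has codimension $m$, so the term of degree $m$ is nonzero. Thus the polynomial $\delta \mapsto \sum a_\eta (\eta,\delta)^m$ is nonzero. It is nonzero at some regular dominant $\delta \in \eta_0 + X$, since these are Zariski dense. The bimodule $\mc{H}(\delta,L)$ is killed by $I$ on the left, so the formula applies to it and gives $\kappa \neq 0$.
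\end{proof}

\section{Goldie Ranks}
In this Section we work over $\bb{C}$. Let $g_A$ be the greatest common divisor of the multiplicities of all equivariant $A$-modules.

\begin{proposition} \label{prop:gcd}
We have $\Grk(A) = \mult(A)/g_A$. The same holds with right modules in place of left modules.
\end{proposition}
\begin{proof}
The two cases are symmetric, and we treat left modules. Put $n = \dim \mc{O}$ and $r = \Grk(A)$. For a finitely generated $A$-module $M$ with a good filtration $M_j$, define $\deg(M)$ by
$$\dim M_j = \deg(M)\,j^n/n! + O(j^{n-1}).$$
This function is additive. It vanishes on $A/Aa$ for $a$ a non-zero-divisor, and hence on all torsion modules. So it is proportional to the length of $\Frac(A) \otimes_A M$. It follows that $\deg(M) \in \bb{Z}\deg(A)/r$ for all $M$, and that $\deg(J) = \deg(A)/r$ for a uniform left ideal $J \subset A$. On equivariant modules, $\deg$ is a fixed positive multiple of $\mult$. It therefore suffices to write $\deg(J)$ as an integer combination of degrees of equivariant modules.\\

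\noindent \textit{Step 1: Degeneration to a Borel-stable ideal.} Let $A_j$ be the standard filtration of $A$, and $\mathbf{A} = \bigoplus_j A_j\hbar^j$ its Rees algebra. This is a Noetherian graded ring with a $G$-action. For $k \geq 0$, consider the sequences of subspaces $J_j \subset A_j$, $0 \leq j \leq k$, such that
$$\dim J_j = \dim (J \cap A_j), \qquad A_iJ_j \subset J_{i+j} \quad (i + j \leq k).$$
They form a nonempty projective $G$-variety. By Borel's theorem, a Borel subgroup $B \subset G$ has fixed points on it. As $k$ varies, the fixed loci form an inverse system of nonempty compact Hausdorff spaces, so their inverse limit is nonempty. A point of the limit is a $B$-stable graded left ideal $\mathbf{J} = \bigoplus_j J_j\hbar^j$ of $\mathbf{A}$ with $\dim J_j = \dim(J \cap A_j)$ for all $j$.\\

\noindent \textit{Step 2: Induction to $G$.} Let $\mc{F}_j$ be the vector bundle $G \times_B J_j$ on $\mc{B} = G/B$. Then $\mc{F} = \bigoplus_j \mc{F}_j$ is a $G$-equivariant graded submodule of $\mathbf{A} \otimes \mathscr{O}_{\mc{B}}$, with fiber $g\mathbf{J}$ at $gB$. For $\mu \in X$, put
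$$\mathbf{H}^i_\mu = H^i(\mc{B}, \mc{F} \otimes \mc{L}_\mu).$$
This is a graded $\mathbf{A}$-module with a compatible $G$-action. It is finitely generated. Indeed, $\mc{F}$ is coherent over the Noetherian sheaf of rings $\mathbf{A} \otimes \mathscr{O}_{\mc{B}}$. Every such sheaf is a quotient of a finite sum of sheaves $\mathbf{A} \otimes \mc{L}_\nu$, and one argues by descending induction on $i$.

Hence $H^i_\mu = \mathbf{H}^i_\mu/(\hbar - 1)\mathbf{H}^i_\mu$ is an equivariant $A$-module. The $\hbar$-torsion of $\mathbf{H}^i_\mu$ has a finite filtration by finitely generated $\gr A$-modules, so its Hilbert function is $O(j^{n-1})$. Therefore
$$\dim H^i(\mc{B}, \mc{F}_j \otimes \mc{L}_\mu) = \deg(H^i_\mu)\,j^n/n! + O(j^{n-1}).$$

\noindent \textit{Step 3: Recovering the fiber.} Since $G$ is simply connected, $K(\mc{B})$ is spanned by the line bundles $\mc{L}_\mu$ \cite{St}. Write the class of a point as a finite sum $\sum n_\mu [\mc{L}_\mu]$ with $n_\mu \in \bb{Z}$. Then for every $j$,
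$$\dim(J \cap A_j) = \mathrm{rank}\,\mc{F}_j = \sum_{\mu,i} (-1)^i n_\mu \dim H^i(\mc{B}, \mc{F}_j \otimes \mc{L}_\mu).$$
Comparing the coefficients of $j^n$ gives $\deg(J) = \sum_{\mu,i} (-1)^i n_\mu \deg(H^i_\mu)$.
\end{proof}

\noindent \textit{Proof of Theorem A.} We use the following facts from \cite[Chapters 4--7]{Ja}.
\begin{itemize}
\item For $x \in W_\lambda$ and dominant $\mu \in \lambda + X$, the sum $\sum_y a_{x,y} \ch M(y\mu)$ is either $0$ or $\ch L(x\mu)$. Every simple highest weight module with weights in $\lambda + X$ arises in this way.
\item When this sum is nonzero, the simple bimodule $\mc{H}(\lambda,L(x\mu))$ has right annihilator $I(x^{-1}\lambda)$.
\item The socle of the bimodule $A$ is $\mc{H}(\lambda,L(d\lambda))$, and the quotient by it has multiplicity $0$.
\end{itemize}
A Harish-Chandra bimodule killed by $I$ on the right has finite length. A composition factor whose right annihilator is strictly larger than $I$ has multiplicity $0$. So Lemma \ref{lem:kappa} and Proposition \ref{prop:gcd}, for right modules, show that the numbers $q_x(\mu)$ with $x \in \mc{C}$ and $\mu$ dominant generate
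$$\bb{Z}\,\kappa \mult(A)/\Grk(A).$$

The dominant $\mu$ include all $\lambda + \sum n_i\varpi_i$ with $n_i \geq 0$. By finite differences, any value of a polynomial on $\lambda + X$ is an integer combination of its values at these points. So the group displayed above is $\Gamma$. Finally, $q_d(\lambda) = \kappa \mult(A)$ by the third fact. \qed

\begin{example} \label{eg:maximal}
Let $d = 1$, so that $I(\lambda)$ is a maximal ideal. Then $\mc{C} = \{1\}$, $a_{1,y} = \mathrm{sgn}(y)$, and $m$ is the number of positive integral roots. The polynomial $q_1$ is skew under $W_\lambda$, hence proportional to the product $\pi(\mu) = \prod \langle \mu, \alpha^\vee \rangle$ over these roots. So
$$\Grk(U/I(\lambda)) = \frac{\pi(\lambda)}{\gcd\{\pi(\mu) \mid \mu \in \lambda + X\}}.$$

Take $G$ of type $E_8$ and $\lambda \in \rho/2 + X$. The integral roots form a system of type $D_8$. Up to a constant and signs, the nonzero values of $\pi$ are the dimensions of the irreducible representations of $Spin(16)$ in two classes, those of the vector representation and of one half-spin representation. Their greatest common divisor is $16$. The weight $\rho/2$ corresponds to the vector representation, so $I(\rho/2)$ is completely prime, in agreement with \cite{AHV}. The half-spin representation gives an ideal of Goldie rank $128/16 = 8$.
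\end{example}

\section{Reduction Modulo $p$}
Let $\lambda$ be a dominant weight, possibly singular, giving the infinitesimal character of $I$. We shall use a finitely generated subring $R \subset \bb{C}$ over which $G$, $\lambda$, $I$ and $\overline{\mc{O}}$ are defined. A \textbf{reduction} is a homomorphism $R \to \bb{F}_p$, and the subscript $\bb{F}$ denotes base change to $\bb{F} = \overline{\bb{F}}_p$. Every such $R$ has reductions for infinitely many $p$, since it maps to a number field. We invert all small primes in $R$, and we allow ourselves to enlarge $R$ finitely many times.

By generic freeness, any finite collection of equivariant modules has $R$-forms whose associated graded modules are free over $R$. Their supports, their multiplicities and their invariants $\Psi$ are then unchanged by reduction, and so is $\psi_{\mc{O}}$. In the same way, we can arrange that finitely many given tensor products, direct summands and cohomology groups commute with reduction.

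\begin{proposition} \label{prop:lift}
If $R$ is large enough, then for every reduction and every equivariant $A_{\bb{F}}$-module $M$, the multiplicity $\mult(M)$ is divisible by $g_A$.
\end{proposition}

The point is that a single $R$ works for all $M$. To prove this we pass to the regular dominant weight $\lambda + \rho$, and arrange that it stays regular after reduction. Let $U_\lambda$ and $U'$ be the central quotients of $U$ at $\lambda$ and $\lambda + \rho$, and let $\mc{D}_\lambda$ and $\mc{D}'$ be the corresponding sheaves of twisted differential operators on $\mc{B}$. For $k = \bb{C}$ or $\bb{F}$, let $K_k$ be the Grothendieck group of equivariant $U'_k$-modules. It is a $\mathrm{Rep}(G)$-module through $M \mapsto M \otimes E$.

Choose weights $\mu_1, \dots, \mu_s$ such that the $e^{\mu_j}$ generate $\bb{Z}[X]$ over $\mathrm{Rep}(G)$. Over $\bb{C}$, put $\Pi_j = \Gamma(\mc{B}, \mc{D}' \otimes \mc{L}_{\mu_j})$.

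\begin{lemma} \label{lem:generate}
If $R$ is large enough, then for $k = \bb{C}$ and for $k = \bb{F}$ the classes of the $\Pi_{j,k}$ generate $K_k$ over $\mathrm{Rep}(G)$.
\end{lemma}
\begin{proof}
The functor $R\Gamma$ is an equivalence from the bounded derived category of coherent $\mc{D}'$-modules to that of finitely generated $U'$-modules, with inverse $\mc{D}' \otimes^L_{U'} -$. This is \cite{BB} for $k = \bb{C}$ and \cite[Theorem 3.2]{BMR} for $k = \bb{F}$. If $M$ is equivariant, so are the cohomology sheaves of $\mc{D}' \otimes^L_{U'} M$. Hence $K_k$ is spanned by the classes $[R\Gamma(\mc{M})]$, where $\mc{M}$ is a coherent $\mc{D}'$-module with a compatible $G$-action.

Give $\mc{M}$ a $G$-stable good filtration, whose terms are equivariant vector bundles. Resolve $\mc{M}$, strictly for the filtrations, by modules $\mc{D}' \otimes \mc{E}$ with $\mc{E}$ an equivariant vector bundle. The fibers of $\gr \mc{D}'$ are polynomial rings in $\dim \mc{B}$ variables. So after $\dim \mc{B}$ steps the kernel $\mc{K}$ has $\gr \mc{K}$ locally free over $\gr \mc{D}'$. If $\mc{E}$ is the lowest nonzero term of the filtration of $\mc{K}$, then $\mc{D}' \otimes \mc{E} \to \mc{K}$ is injective, and its cokernel has the same property with smaller rank. Thus $[\mc{M}]$ is an integer combination of classes $[\mc{D}' \otimes \mc{E}]$.

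It follows that the $\mathrm{Rep}(G)$-linear map $\mc{E} \mapsto [R\Gamma(\mc{D}' \otimes \mc{E})]$ from $K^G(\mc{B}) = \bb{Z}[X]$ to $K_k$ is onto. Over $\bb{C}$ the sheaves $\mc{D}' \otimes \mc{L}_{\mu_j}$ have no higher cohomology. For large $R$ their cohomology commutes with reduction, so the map sends $e^{\mu_j}$ to $[\Pi_{j,k}]$.
\end{proof}

Over $\bb{C}$, the equivariant $U'$-modules have finite length, and the projective ones are the direct summands of the modules $U' \otimes E$. Let $P$ be projective, put $P^* = \Hom_{U'}(P,U')$, and consider the functor
$$\Theta_P(M) = P^* \otimes_{U'} M = \Hom_{U'}(P,M).$$
Here $P^*$ is a Harish-Chandra bimodule, and $\Theta_P(M)$ is a direct summand of $E^* \otimes M$ with the diagonal action of $\mf{g}$. So $\Theta_P$ is exact, its values are equivariant modules supported on $\mc{N}$, and it commutes with $M \mapsto M \otimes E'$. Once the idempotent defining $P$ is defined over $R$, all this remains true over $\bb{F}$. We obtain $\mathrm{Rep}(G)$-linear maps
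$$\Psi \circ \Theta_P \colon K_k \longrightarrow \mathrm{Rep}(G) \qquad (k = \bb{C}, \bb{F}).$$

\noindent \textit{Proof of Proposition \ref{prop:lift}.} We first make some choices over $\bb{C}$. Let $P_0 = \Gamma(\mc{B}, \mc{L}_\rho \otimes \mc{D}_\lambda)$, a $(U',U_\lambda)$-bimodule. By \cite{BB}, the functor $\mc{M} \mapsto \Gamma(\mc{L}_\rho \otimes \mc{M})$ is an equivalence from $\mc{D}_\lambda$-modules to $U'$-modules, and $\Gamma$ is exact on $\mc{D}_\lambda$-modules. Hence $P_0$ is a projective equivariant $U'$-module and $P_0^* \otimes_{U'} P_0 \cong U_\lambda$. Writing $\Theta_0 = \Theta_{P_0}$, we get
\begin{equation} \label{eq:theta0}
\Theta_0(P_0 \otimes_{U_\lambda} M) \cong M
\end{equation}
for all equivariant $U_\lambda$-modules $M$.

Put $C = P_0 \otimes_{U_\lambda} A$. Let $\Sigma$ be the set of simple equivariant $U'$-modules that occur in $C \otimes E$ for some $E$. If $L \in \Sigma$, then $\Theta_0(L)$ is a subquotient of $A \otimes E$, so it is an $A$-module.

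Now let $L \notin \Sigma$ be simple, with projective cover $P_L$, and write $\Theta_L = \Theta_{P_L}$. For every equivariant $U'$-module $N$,
\begin{equation} \label{eq:count}
\dim \Theta_L(N)^G = [N : L].
\end{equation}
Taking $N = C \otimes E$ gives $(\Theta_L(C) \otimes E)^G = 0$ for all $E$. Therefore $\Theta_L(C) = 0$.

The ring $\mathrm{Rep}(G)$ is Noetherian, and $K_{\bb{C}}$ is finitely generated over it by Lemma \ref{lem:generate}. So there are $L_1, \dots, L_b \notin \Sigma$ such that every $\Psi \circ \Theta_L$ with $L \notin \Sigma$ is a $\mathrm{Rep}(G)$-linear combination of the $\Psi \circ \Theta_{L_i}$. Write $\Theta_i = \Theta_{L_i}$ for $1 \leq i \leq b$. By Lemma \ref{lem:psi}(c) and \eqref{eq:count}, we conclude:
\begin{equation} \label{eq:test}
\text{if } \xi \in K_{\bb{C}} \text{ and } \Psi(\Theta_i\xi) = 0 \text{ for } 1 \leq i \leq b, \text{ then } \xi \in \sum_{L \in \Sigma} \bb{Z}[L].
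\end{equation}

Choose $R$ so large that, for every reduction, Lemma \ref{lem:generate} and \eqref{eq:theta0} hold over $\bb{F}$, $\Theta_i(C_{\bb{F}}) = 0$ for $1 \leq i \leq b$, and
$$\Psi(\Theta_i \Pi_{j,\bb{F}}) = \Psi(\Theta_i \Pi_j) \qquad (0 \leq i \leq b,\ 1 \leq j \leq s).$$
This involves only finitely many modules and bimodules.

Let $M$ be an equivariant $A_{\bb{F}}$-module, and put
$$M' = P_{0,\bb{F}} \otimes_{U_{\lambda,\bb{F}}} M = C_{\bb{F}} \otimes_{A_{\bb{F}}} M.$$
Then $\Theta_0(M') \cong M$, and $\Theta_i(M') = 0$ for $1 \leq i \leq b$. Write $[M'] = \sum_j r_j [\Pi_{j,\bb{F}}]$ with $r_j \in \mathrm{Rep}(G)$, and define
$$\xi = \sum_j r_j[\Pi_j] \in K_{\bb{C}}.$$
By our choice of $R$, we have $\Psi(\Theta_i\xi) = \Psi(\Theta_i M')$ for $0 \leq i \leq b$. The cases $i \geq 1$ and \eqref{eq:test} give $\xi = \sum_{L \in \Sigma} n_L[L]$ with $n_L \in \bb{Z}$. The case $i = 0$ then gives
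$$\Psi(M) = \sum_{L \in \Sigma} n_L \Psi(\Theta_0 L).$$
Compare the terms of degree $2m$. Since $\psi_{\mc{O}} \neq 0$, we get $\mult(M) = \sum n_L \mult(\Theta_0 L)$. Each $\Theta_0 L$ is an equivariant $A$-module over $\bb{C}$, so $g_A$ divides this sum. \qed

\section{Finite $W$-algebras and Completely Prime Ideals} \label{sec:W}
Let $\mf{g} = \bigoplus \mf{g}(i)$ be the grading by $\mathrm{ad}\,h$, and $\chi = (e,-)$. Let $N \subset G$ be the unipotent subgroup with Lie algebra $\mf{g}(\leq -1)$, and put
$$\mf{m}_\chi = \{x - \chi(x) \mid x \in \mf{g}(\leq -2)\}, \qquad \mc{Y} = U/U\mf{m}_\chi, \qquad \mc{W} = \mc{Y}^N.$$
Then $\mc{W}$ is the \textbf{finite $W$-algebra}, $\mc{Y}$ is a $(U,\mc{W})$-bimodule, and $Q$ acts on both. They carry the Kazhdan filtration, in which $\mf{g}(i)$ has degree $i + 2$. Let $\mc{S} = e + \mf{g}^f$ be the Slodowy slice. We use the following results.

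\begin{theorem}[\cite{P1}, \cite{GG}, \cite{Gi}, \cite{Lo1}, \cite{Lo2}] \label{thm:W} \mbox{}
\begin{enumerate}
\item[(a)] The action map $N \times \mc{S} \to e + \mf{g}(\leq 1)$ is an isomorphism, and $\gr \mc{Y} = R(e + \mf{g}(\leq 1))$. Restriction to $\mc{S}$ gives an isomorphism $\gr \mc{W} \cong R(\mc{S})$.
\item[(b)] The functor $M \mapsto M_\dagger = (M/M\mf{m}_\chi)^N$ from Harish-Chandra bimodules to $Q$-equivariant $\mc{W}$-bimodules is exact, and $M/M\mf{m}_\chi \cong \mc{Y} \otimes_{\mc{W}} M_\dagger$. If $\gr M$ is supported on $\overline{\mc{O}}$, then $\dim M_\dagger = \mult(M)$.
\item[(c)] The quotient $A_\dagger$ of $\mc{W}$ is a semisimple algebra, and $Q$ permutes its simple modules transitively.
\end{enumerate}
\end{theorem}

The module $V$ of the Introduction is any simple $A_\dagger$-module. By (b) and (c),
\begin{equation} \label{eq:multA}
\mult(A) = [Q : Q_V]\,(\dim V)^2.
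\end{equation}
The finite dimensional $Q$-equivariant $A_\dagger$-modules are the modules $\Ind_{Q_V}^Q(V \otimes \tau^*)$, where $\tau$ is a projective representation of $Q_V$ with the same multiplier as $V$. So the greatest common divisor of their dimensions is
\begin{equation} \label{eq:D}
D = [Q : Q_V] \cdot \dim V \cdot d_V.
\end{equation}
We must show that $D = g_A$. Put $\mf{a} = [f, \mf{g}(\geq 1)]$. This subspace is $Q$-stable, and
\begin{equation} \label{eq:slice}
\mf{g}(\geq -1) = \mf{a} \oplus \mf{g}^e, \qquad \mc{S} = \{y \in e + \mf{g}(\leq 1) \mid (y,\mf{a}) = 0\}.
\end{equation}

\begin{proposition} \label{prop:modp}
Let $Z$ be a finite dimensional $Q$-equivariant $A_\dagger$-module. If $R$ is large enough, then for every reduction there is an equivariant $A_{\bb{F}}$-module of multiplicity $p^{\dim \mf{a}} \dim Z$.
\end{proposition}
\begin{proof}
Let $\mc{Z} \subset U_{\bb{F}}$ be the $p$-center, generated by the elements $x^p - x^{[p]}$ with $x \in \mf{g}_{\bb{F}}$. Its spectrum is the Frobenius twist $\mf{g}_{\bb{F}}^{(1)}$. We write $e^{(1)}$ for the point at which $x^p - x^{[p]}$ takes the value $\chi(x)^p$. Since $\lambda$ reduces to an $\bb{F}_p$-rational weight, the support of $A_{\bb{F}}$ over $\mc{Z}$ is nilpotent \cite[Section 3.1]{BMR}. It is $G$-stable, hence a cone, so it agrees with the support of $\gr A_{\bb{F}}$ over $\gr \mc{Z} = S(\mf{g}_{\bb{F}})^p$. Thus it is $\overline{\mc{O}}^{(1)}$. Moreover, the length over $\mc{Z}$ of an equivariant $A_{\bb{F}}$-module $M$, at the generic point of this cone, is that of $\gr M$ over $\gr \mc{Z}$. It therefore equals
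\begin{equation} \label{eq:length}
p^{\dim \mc{O}} \mult(M).
\end{equation}

\noindent \textit{Step 1: A finite dimensional $Q$-equivariant module.} Over $\bb{C}$, put $Y = \mc{Y} \otimes_{\mc{W}} Z$. By Theorem \ref{thm:W}(b), $Y = (A/A\mf{m}_\chi) \otimes_{A_\dagger} Z$, so it is an $A$-module with a compatible action of $Q$. By Theorem \ref{thm:W}(a), \eqref{eq:slice} and the graded Nakayama lemma, $\gr \mc{Y} = S(\mf{a}) \otimes \gr \mc{W}$. So if we place $Z$ in Kazhdan degree $0$, then $\gr Y$ is free over $S(\mf{a})$ of rank $\dim Z$. For large $R$, the same holds for $Y_{\bb{F}}$.

For $x \in \mf{g}(i)$, the element $x^{[p]}$ lies in $\mf{g}(pi)$, so $x^p - x^{[p]}$ has Kazhdan symbol $x^p$. Hence $Y_{\bb{F}}$ is free of rank $p^{\dim \mf{a}}\dim Z$ over the polynomial ring generated by the $x^p - x^{[p]}$ with $x \in \mf{a}$. These elements are central and span a $Q$-stable space. Therefore
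$$F = Y_{\bb{F}} \Big/ \sum_{x \in \mf{a}} (x^p - x^{[p]})\,Y_{\bb{F}}$$
is a $Q$-equivariant $A_{\bb{F}}$-module of dimension $p^{\dim \mf{a}} \dim Z$.

Let $x \in \mf{g}(\leq -2)$. Then $x$ acts by $\chi(x)$ on the generating subspace $1 \otimes Z$, and $x^{[p]} = 0$ because $p$ is large. So $x^p - x^{[p]}$ acts on $F$ by $\chi(x)^p$. By \eqref{eq:slice}, the support of $F$ over $\mc{Z}$ lies in $\mc{S}^{(1)} \cap \overline{\mc{O}}^{(1)} = \{e^{(1)}\}$.\\

\noindent \textit{Step 2: Extending the action to the centralizer of $e$.} For large $R$, the centralizer of $e$ in $G_{\bb{F}}$ is smooth, and equals $G_e = Q \ltimes H$ with $H$ connected and unipotent. Let $\bar{A}$ be the largest semisimple quotient of the fiber of $A_{\bb{F}}$ at $e^{(1)}$. The group $G_e$ acts on $\bar{A}$. A power of the kernel of $A_{\bb{F}} \to \bar{A}$ kills $F$. Passing to the associated graded module for the powers of this kernel, we may assume that $F$ is a $Q$-equivariant $\bar{A}$-module.

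The connected group $H$ preserves each simple factor of $\bar{A}$, and acts on it through a unipotent subgroup of a projective linear group. Such a subgroup is conjugate into the unitriangular matrices. So the action lifts to a homomorphism $\iota \colon H \to \bar{A}^\times$. The lift is unique, because $H$ has no nontrivial characters, and therefore it is $Q$-equivariant. Letting $H$ act through $\iota$ makes $F$ a $G_e$-equivariant $\bar{A}$-module.\\

\noindent \textit{Step 3: Induction to $G$.} Let $A_{\bb{F}}$ act on
$$\Ind_{G_e}^G(F) = \{\phi \colon G \to F \text{ regular} \mid \phi(gu) = u^{-1}\phi(g) \text{ for } u \in G_e\}$$
by $(a\phi)(g) = (g^{-1}a)\phi(g)$. This is compatible with the action of $G$. The module is the space of sections of a vector bundle of rank $\dim F$ on the quasi-affine variety $\mc{O}$, and $\mc{Z}$ acts on it through the Frobenius map $\mc{O} \to \mc{O}^{(1)}$. Its length at the generic point of $\mc{O}^{(1)}$ is therefore $p^{\dim \mc{O}}\dim F$. Choose a finitely generated $G$-stable $A_{\bb{F}}$-submodule $M$ with the same generic length. By \eqref{eq:length}, $\mult(M) = \dim F$.
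\end{proof}

\noindent \textit{Proof of Theorem B.} If $M$ is an equivariant $A$-module over $\bb{C}$, then $M_\dagger$ is a $Q$-equivariant $A_\dagger$-module of dimension $\mult(M)$. So $D$ divides $g_A$.

Conversely, let $Z$ be a finite dimensional $Q$-equivariant $A_\dagger$-module. Take $R$ large enough for Propositions \ref{prop:lift} and \ref{prop:modp}, and a reduction with $p \nmid g_A$. Then $g_A$ divides $p^{\dim \mf{a}}\dim Z$, and hence divides $\dim Z$. So $g_A$ divides $D$.

Thus $g_A = D$. Proposition \ref{prop:gcd}, together with \eqref{eq:multA} and \eqref{eq:D}, gives
$$\Grk(A) = \frac{\mult(A)}{D} = \frac{\dim V}{d_V}. \qed$$

\begin{corollary} \label{cor:cp}
A primitive ideal $I$ is completely prime if and only if $\dim V = d_V$. If $Q$ is connected and its derived group is simply connected, then $\mult(U/I) = \Grk(U/I)^2$. For such orbits, $I$ is completely prime if and only if $\gr(U/I)$ agrees with $R(\overline{\mc{O}})$ along $\mc{O}$.
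\end{corollary}
\begin{proof}
The first statement is Theorem B. Under the hypothesis on $Q$, we have $Q_V = Q$, and every projective representation of $Q$ lifts to a linear one. So $d_V = 1$, and the rest follows from \eqref{eq:multA}.
\end{proof}

Some hypothesis on $Q$ is needed, as the example from the Introduction shows.

\begin{example} \label{eg:sp6}
Let $G = Sp(6,\bb{C})$, $\lambda = (\frac{3}{2},1,\frac{1}{2})$ and $A = U/I(\lambda)$. This belongs to the family considered in \cite{P2}. Here $m = 3$, $\mc{O} = [2,2,2]$ and $Q = O(3,\bb{C})$. With $\rho' = (1,0,-1)$, we have
$$A \cong \sum_{w \in W_\lambda} \mathrm{sgn}(w) \Ind_T^G(w\lambda - \lambda), \qquad R(\mc{O}) \cong \sum_{w \in S_3} \mathrm{sgn}(w) \Ind_T^G(w\rho' - \rho').$$
For the standard inner product,
$$\sum_{w \in W_\lambda} \mathrm{sgn}(w)\,(w\lambda,\lambda)^3 = 48, \qquad \sum_{w \in S_3} \mathrm{sgn}(w)\,(w\rho',\rho')^3 = 12.$$
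The proof of Lemma \ref{lem:kappa} then gives $\mult(A) = 4$. Since $Q$ is generated by its identity component and the center of $G$, we have $Q_V = Q$, and so $\dim V = 2$. By Theorem A the algebra $A$ is a domain, so Theorem B gives $d_V = 2$. Thus $V$ is the spin representation of $SO(3,\bb{C})$. The algebra $A$ quantizes a quaternion division algebra over the function field of $\mc{O}$. It is not a quantization of any cover of $\mc{O}$, since the covers have degree at most $2$.
\end{example}

\begin{thebibliography}{30}

\bibitem{AHV}
J. Adams, J.-S. Huang and D. Vogan,
\emph{Functions on the model orbit in $E_8$},
Represent. Theory \textbf{2}, 224-263,
1998

\bibitem{B}
D. Barbasch,
\emph{Regular functions on covers of nilpotent coadjoint orbits},
arXiv:0810.0688

\bibitem{BW}
D. Barbasch and K. D. Wong,
\emph{Admissible modules and normality of classical nilpotent orbits I},
arXiv:1801.06909

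\bibitem{BB}
A. Beilinson and J. Bernstein,
\emph{Localisation de $\mf{g}$-modules},
C. R. Acad. Sci. Paris \textbf{292}, 15-18,
1981

\bibitem{BG}
J. Bernstein and S. Gelfand,
\emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras},
Compositio Math. \textbf{41}, 245-285,
1980

\bibitem{Be}
R. Bezrukavnikov,
\emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone},
Represent. Theory \textbf{7}, 1-18,
2003

\bibitem{BL}
R. Bezrukavnikov and I. Losev,
\emph{Dimensions of modular irreducible representations of semisimple Lie algebras},
J. Amer. Math. Soc. \textbf{36},
2023

\bibitem{BMR}
R. Bezrukavnikov, I. Mirkovi\'c and D. Rumynin,
\emph{Localization of modules for a semisimple Lie algebra in prime characteristic},
Ann. of Math. \textbf{167}, 945-991,
2008

\bibitem{Bru}
J. Brundan,
\emph{M{\oe}glin's theorem and Goldie rank polynomials in Cartan type A},
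Compos. Math. \textbf{147}, 1741-1771,
2011

\bibitem{GG}
W. L. Gan and V. Ginzburg,
\emph{Quantization of Slodowy slices},
Int. Math. Res. Not., 243-255,
2002

\bibitem{Gi}
V. Ginzburg,
\emph{Harish-Chandra bimodules for quantized Slodowy slices},
Represent. Theory \textbf{13}, 236-271,
2009

\bibitem{Ja}
J. C. Jantzen,
\emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren},
Springer,
1983

\bibitem{J1}
A. Joseph,
\emph{Goldie rank in the enveloping algebra of a semisimple Lie algebra I, II},
J. Algebra \textbf{65}, 269-306,
1980

\bibitem{J2}
A. Joseph,
\emph{On the associated variety of a primitive ideal},
J. Algebra \textbf{93}, 509-523,
1985

\bibitem{Lo1}
I. Losev,
\emph{Quantized symplectic actions and W-algebras},
J. Amer. Math. Soc. \textbf{23}, 35-59,
2010

\bibitem{Lo2}
I. Losev,
\emph{Finite-dimensional representations of W-algebras},
Duke Math. J. \textbf{159}, 99-143,
2011

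\bibitem{Lo3}
I. Losev,
\emph{Dimensions of irreducible modules over W-algebras and Goldie ranks},
Invent. Math. \textbf{200}, 849-923,
2015

\bibitem{LMM}
I. Losev, L. Mason-Brown and D. Matvieievskyi,
\emph{Unipotent ideals and Harish-Chandra bimodules},
arXiv:2108.03453

\bibitem{LP}
I. Losev and I. Panin,
\emph{Goldie ranks of primitive ideals and indexes of equivariant Azumaya algebras},
Mosc. Math. J. \textbf{21}, 383-399,
2021

\bibitem{MG}
W. McGovern,
\emph{Completely Prime Maximal Ideals and Quantization},
Mem. Amer. Math. Soc. \textbf{519},
1994

\bibitem{Me}
A. Merkurjev,
\emph{Comparison of the equivariant and the standard $K$-theory of algebraic varieties},
St. Petersburg Math. J. \textbf{9}, 815-850,
1998

\bibitem{MS}
E. Miller and B. Sturmfels,
\emph{Combinatorial Commutative Algebra},
Springer,
2005

\bibitem{Mo}
C. M{\oe}glin,
\emph{Id\'eaux compl\`etement premiers de l'alg\`ebre enveloppante de $\mf{gl}_n(\bb{C})$},
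J. Algebra \textbf{106}, 287-366,
1987

\bibitem{P1}
A. Premet,
\emph{Special transverse slices and their enveloping algebras},
Adv. Math. \textbf{170}, 1-55,
2002

\bibitem{P2}
A. Premet,
\emph{Enveloping algebras of Slodowy slices and Goldie rank},
Transform. Groups \textbf{16}, 857-888,
2011

\bibitem{St}
R. Steinberg,
\emph{On a theorem of Pittie},
Topology \textbf{14}, 173-177,
1975

\bibitem{V}
D. Vogan,
\emph{The orbit method and primitive ideals for semisimple Lie algebras},
CMS Conf. Proc. \textbf{5}, 281-316,
1986

\bibitem{W}
K. D. Wong,
\emph{Quantization of special symplectic nilpotent orbits and normality of their closures},
arXiv:1302.6627

\end{thebibliography}
\end{document}
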